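\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\A{\mathbb A}
\def\cO{\mathcal O}\def\cN{\mathcal N}\def\cP{\mathcal P}
\def\cV{\mathcal V}\def\cS{\mathcal S}\def\cM{\mathcal M}
\def\sA{\mathscr A}\def\sL{\mathscr L}
\def\fo{\mathfrak o}\def\fO{\mathfrak O}\def\fp{\mathfrak p}
\def\fq{\mathfrak q}\def\ff{\mathfrak f}
\def\bG{\mathbf G}\def\bT{\mathbf T}\def\bB{\mathbf B}
\def\bq{\mathbf q}\def\br{\mathbf r}\def\be{\mathbf e}
\def\sm{\mathsf m}\def\sn{\mathsf n}\def\su{\mathsf u}
\def\st{\mathsf t}\def\sw{\mathsf w}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\diag}{diag}
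\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Av}{Av}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[The main conjecture for Hilbert modular forms]{The cyclotomic main conjecture for Hilbert modular forms, and the Iwasawa $\lambda$-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the cyclotomic Iwasawa main conjecture, up to a power of $p$, for every nearly ordinary Hilbert cusp form of cohomological weight, where $p$ is an odd prime unramified in the base field. There is no hypothesis on the residual representation, the level, the character, or the degree of the field. In particular the algebraic and analytic $\lambda$-invariants agree. This extends a theorem of Y.\,Hirano, and under his hypotheses it gives the main conjecture integrally.
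\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}
\subsection{Introduction}

In this paper, we compare the Selmer group of a Hilbert cusp form with its $p$-adic $L$-function. Hirano \cite{Hira}, following R.\,Greenberg and V.\,Vatsal \cite{Gre--Vat}, showed that the two have the same $\lambda$-invariant for certain twists of certain residually reducible forms of weight $2$. We show that they have the same zeros, with multiplicities, for all nearly ordinary forms of cohomological weight.

Let $F$ be a totally real field, $J_F$ its set of real places, and $p$ an odd prime unramified in $F$. Fix an isomorphism $\overline\Q_p\simeq\mathbb C$, and let $\cO$ be the ring of integers of a large finite extension of $\Q_p$. Let $F_\infty/F$ be the cyclotomic $\Z_p$-extension, $\Gamma$ its Galois group, and $\Lambda=\cO[[\Gamma]]$.

Let $\pi$ be the cuspidal representation of $\GL_2(\A_F)$, with central character of finite order, attached to a Hilbert newform of any level and of weight $(k+2a_\iota)_{\iota\in J_F}$. Here $k\ge2$ and $\min a_\iota=0$. We normalize its Galois representation $\rho_\pi$ so that the eigenvalues of $\Frob_v$ are $q_v^{(k-1)/2}$ times the Satake parameters. We say that $\pi$ is \emph{nearly ordinary} if, for each $v|p$, the normalized Jacquet module of $\pi_v$ contains a character $\alpha_v$ such that
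\[
\alpha_v(b)|b|^{-(k-1)/2}\prod_{\iota|v}\iota(b)^{a_\iota}\ \text{ is a $p$-adic unit for all } b\in F_v^\times.
\]
Then $\rho_\pi|_{G_v}$ has a stable line $\rho_v^+$ carrying the larger Hodge--Tate weights. This class contains the $p$-ordinary forms and is stable under all twists of finite order.

Let $A$ be the quotient of $\rho_\pi$ by a stable lattice, and $A_v^+$ the image of $\rho_v^+$. The Selmer group $\Sel(F_\infty,A)$ consists of the classes in $H^1(F_\infty,A)$ which vanish at every $w\nmid p$, and vanish in $H^1(I_w,A/A_v^+)$ for every $w|v|p$. Let $X(\pi)$ be its Pontryagin dual, with the contragredient action of $\Gamma$. We put $\ch X(\pi)=0$ if $X(\pi)$ is not $\Lambda$-torsion. Let $\sL_p(\pi)\in\Lambda[1/p]$ be the $p$-adic $L$-function (\S\ref{ss:L}).

\begin{thm}\label{main}
For every nearly ordinary $\pi$ as above,
\[
\ch X(\pi)=(\sL_p(\pi))\quad\text{as ideals of }\Lambda[1/p].
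\]
In particular, the following hold.
\begin{enumerate}[$(1)$]
\item $X(\pi)$ is $\Lambda$-torsion if and only if $\sL_p(\pi)\ne0$. Both hold if $k\ge3$.
\item In that case $\lambda^{\mathrm{alg}}_\pi=\lambda^{\mathrm{an}}_\pi$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Let $\mathbf f$ be a $p$-ordinary newform of parallel weight $2$ and level prime to $p$. Assume that $\bar\rho_{\mathbf f}\sim\mat{\varphi}{*}{0}{\psi}$, where $\varphi$ is totally even and ramified at all $v|p$, and $\psi$ is totally odd and unramified at all $v|p$. Assume that the algebraic $\mu$-invariants of $\varphi$ and $\psi$ vanish.
\begin{enumerate}[$(1)$]
\item We have $\sL_p(\mathbf f)\neq0$, and its distinguished polynomial generates $\ch X(\mathbf f)$ in $\Lambda$.
\item Under all the hypotheses of \cite[Theorem 0.1]{Hira}, the function $\sL_p(\mathbf f,\chi,T)$ defined there with the canonical period generates $\ch X(\mathbf f\otimes\chi)$ in $\Lambda$.
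\end{enumerate}
\end{cor}

Thus the equality of $\lambda$-invariants in \cite[Theorem 0.1]{Hira} holds without the two torsion-freeness assumptions on cohomology, without $h_F^+=1$ or $p\ge[F:\Q]+2$, and without twisting.

For $F=\Q$, one divisibility is due to K.\,Kato \cite{Kato}. The other was proved by C.\,Skinner and E.\,Urban \cite{Ski--Ur} in many residually irreducible cases, and in \cite{Gre--Vat} and \cite{CGS} in many residually reducible cases. For general $F$, X.\,Wan \cite{Wan} extended the divisibility of Skinner and Urban under hypotheses which include residual irreducibility. T.\,Hara and T.\,Ochiai \cite{Ha--Och} studied forms with complex multiplication. Our proof uses none of these divisibilities and no Euler system.

\begin{rem}
We do not determine the power of $p$, except in Corollary \ref{cor} (2). When $k=2$, we do not prove in general that the two sides of Theorem \ref{main} are non-zero. We do not treat $p=2$ or primes ramified in $F$.
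\end{rem}

Here is an outline of the proof. For a twist $V$ of $\rho_\pi$, we deform the characteristic power series and the $p$-adic $L$-function to power series $\sA(V)$ and $\sL(V)$ in additional variables, which come from auxiliary primes. For this we use ultraprimes, following N.\,Sweeting \cite{Swe}. Let $\cN$ be the cyclotomic character and $\epsilon$ the character of a CM extension of $F$. We put $V'=V\epsilon\cN$.

\textbf{Step 1.} To prove that $\sL(V)$ divides $\sA(V)\sL(V')$ times some extra factors.

As in \cite{Ski--Ur}, we use congruences between cusp forms and Klingen Eisenstein series on $\mathrm U(2,2)$. We do not need to show that any Fourier coefficient is a unit. We only compute an average of Fourier coefficients, which is essentially $\sL(V')/\sL(V)$. Formulas of this kind go back to S.\,B\"ocherer \cite{Boc}, and the unfolding is that of \cite{GPR}. The idea that ratios of consecutive critical values govern congruences is due to G.\,Harder \cite{Har}.

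\textbf{Step 2.} To prove that $\sA(V)$ divides $\sL(V)$.

We choose auxiliary primes so that every local component of the zero locus of a given algebraic factor contains the previous parameter space. The choice is modelled on the transverse conditions of \cite{Maz--Ru}. It allows us to remove extra factors and to reverse the divisibility.

\textbf{Step 3.} To prove that $u(V)=\sL(V)/\sA(V)$ has no zeros.

By Steps 1 and 2, $u(V)$ divides $u(V')$ up to Euler factors. By iteration, a zero of $u(V)$ would produce infinitely many zeros of a non-zero $p$-adic $L$-function.

The paper is arranged as follows. In \S\ref{s:fam}, we construct $\sA$ and $\sL$ and choose the auxiliary primes. In \S\ref{s:Eis}, we compute the average of Fourier coefficients. In \S\ref{s:cong}, we complete Step 1. In \S\ref{s:proof}, we carry out Steps 2 and 3.

\subsection{Notation}
For a finite place $v$, we write $\fo_v,\varpi_v,q_v,G_v,I_v$ for the usual local objects. The Frobenius $\Frob_v$ is arithmetic and corresponds to $\varpi_v$, so $\cN$ corresponds to $|\cdot|^{-1}$. We give $\cN$ Hodge--Tate weight $1$. Let $\be$ be the standard additive character of $\A_F/F$. Additive measures are self-dual. For a ramified character $\mu$ of $F_v^\times$, we put $\mathfrak g(\mu)=\int\mu(y)\be(y)\,dy/|y|$. If $v|p$ and $\mu$ has conductor $\varpi_v^c$, only $v(y)=-c$ contributes. We enlarge $\cO$ whenever convenient, and omit $\otimes$ in twists by characters.

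\section{Selmer groups and $p$-adic $L$-functions in families}\label{s:fam}

\subsection{Families}
In this subsection, we introduce the auxiliary variables.

Let $\cV$ be the set of twists $\rho_\pi\eta y$, where $\eta$ has finite order and $y$ is a continuous character of $\Gamma$. Below, $U$ denotes either a member of $\cV$ or a character $\det(V)\eta$, where $V\in\cV$ and $\eta$ is trivial or a totally odd quadratic character.

\begin{lem}\label{gstar}
The commutator subgroup of $G_{F(\mu_{p^\infty})}$ contains an element $g_*$ such that $1$ is not an eigenvalue of $\rho_\pi(g_*)$.
\end{lem}
\begin{proof}
Suppose that $\rho_\pi$ becomes reducible over $F(\mu_{p^\infty})$. Then it is isomorphic to its twist by a quadratic character ramified at $v|p$. This is impossible, as the two constituents of $\rho_\pi|_{G_v}$ have different weights. So the commutator subgroup acts non-trivially. It acts semisimply and with determinant $1$, so some element has trace different from $2$.
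\end{proof}

Fix a non-principal ultrafilter on the set of positive integers $m$. Limits and the words ``almost all $m$'' refer to it. Let $\bG\supset G_F$ be the ultrapower of $G_F$. A function on $\bG$ is \emph{admissible} if it is the pointwise limit of locally constant functions on $G_F$ with values in a fixed profinite set.

An \emph{ultraprime} is a sequence $\bq=(\fq_m)$ of primes of $F$ whose norms tend to infinity. It has a Frobenius element $\phi_\bq\in\bG$ and a generator $\tau_\bq\in\bG$ of pro-$p$ inertia, normalized by a fixed basis of $\Z_p(1)$. Suppose that $g\in\bG$ and finitely many admissible functions are given. By the Chebotarev theorem, there is a new ultraprime $\bq$ at which these functions are unramified and take the same values on $\phi_\bq$ as on $g$. We say that $\bq$ \emph{realizes} $g$.

Let $h$ be the class number of $F$ and $\delta_a$ the Kummer cocycle of $a\in F^\times$. Let $\bG^0\subset\bG$ be the subgroup on which $\cN$ and the $\delta_a$ with $a\in\fo_F^\times$ are trivial. Suppose that $\phi_\bq\in\bG^0$. For some $e_m\to\infty$, the rule
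\[
\mathfrak a\longmapsto\pm\delta_a(\Frob_{\fq_m})\bmod p^{e_m},\qquad\mathfrak a^h=(a),
\]
defines a character of the ray class group modulo $\fq_m$. Its limit is an admissible homomorphism $\ell_\bq:\bG\to\Z_p$, ramified only at $\bq$. We fix the sign so that $\ell_\bq(\tau_\bq)=h$.

We fix two ultraprimes. The first, $\bq_1$, realizes $g_*$. By Kummer theory there is $g\in G_F\cap\bG^0$ such that $\delta_a(g)\ne0$ whenever $(a)=v^h$ with $v|p$. Let $\bq_2$ realize $\tau_{\bq_1}^ig$. For a suitable $i\in\Z$, the numbers $\ell_{\bq_1}(\phi_{\bq_2})$, $\ell_{\bq_2}(\phi_{\bq_1})$, and $\ell_{\bq_2}(\Frob_v)$ for $v|p$ are then all non-zero.

A \emph{family} is a list $Q=(\bq_1,\bq_2,\dots,\bq_r)$ of distinct ultraprimes with Frobenius in $\bG^0$, beginning with these two, such that for each $i\ge2$ there is $j<i$ with $\ell_{\bq_j}(\phi_{\bq_i})\neq0$. Put $\ell_i=\ell_{\bq_i}$, and let $\ell_0$ be the map $G_F\to\Gamma\simeq\Z_p$. We put
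\[
R^\circ=\cO[[X_0,\dots,X_r]],\qquad R=R^\circ[1/p],\qquad\Psi=\prod_{i=0}^r(1+X_i)^{\ell_i}.
\]
Thus $\Psi$ is the limit of characters $\Psi_m:G_F\to\cO[\Delta_m]^\times$, where $\Delta_m=(\Z/p^{e_m})^{r+1}$. We put $U_\Psi=U\otimes\Psi^{e(U)}$, where $e(U)=2/\dim U$. For a maximal ideal (``point'') $z$ of $R$, let $U_z$ be the specialization of $U_\Psi$.

Given a finite set $\cS$ of representations $U$, we call $z$ \emph{good} if:
\begin{enumerate}[(G1)]
\item $\Psi_z(\tau_\bq)$ has infinite order for some $\bq\in Q$;
\item no $U_z$ has non-zero invariants under the decomposition group at any $\bq\in Q$;
\item no $U_z|_{G_v}$ with $v|p$ has $1$ or $\cN$ as a constituent.
\end{enumerate}
The map $(\ell_0,\dots,\ell_r)$ has rank $2$ on each decomposition group in (G2) and (G3), and $r\ge2$. So the other points lie in an analytic subset of codimension $2$ of the open polydisc. Since $R$ is factorial, \emph{a divisibility in $R$ may be checked in the local rings $R_z$ at good points}.

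\subsection{Selmer complexes}
In this subsection, we define the algebraic side.

For $v|p$, let $U_v^-$ be the quotient of $U$ by the line $U_v^+$ if $U\in\cV$. Put $U_v^-=U$ if $U$ is an odd character, and $U_v^-=0$ if $U$ is an even character. Let $S$ be a finite set of primes not above $p$, containing those at which $U$ ramifies. Let $\Sigma_m$ consist of $S$, the $\fq_{i,m}$, and the places above $p\infty$. We put
\[
\cP_v(U)=\det(1-q_v^{-1}\Frob_v\mid(U_\Psi)_{I_v}),\qquad\cP_S(U)=\prod_{v\in S}\cP_v(U).
\]
These are non-zero because $\ell_0(\Frob_v)\neq0$. For a stable lattice $L\subset U$, consider the Selmer complex \cite{Nek}
\[
\mathrm{Cone}\Big(R\Gamma(G_{F,\Sigma_m},L\otimes\Psi_m^{e(U)})\to\bigoplus_{v|p}R\Gamma(G_v,L_v^-\otimes\Psi_m^{e(U)})\Big)[-1].
\]
It is perfect over $\cO[\Delta_m]$ and has Euler characteristic $0$. Since $\sharp\Sigma_m$ is constant, the ranks in its minimal model are bounded. Taking the limit of the differentials and inverting $p$, we get a perfect complex $C^S(U)$ over $R$. Imposing the unramified conditions at $S$ gives a second complex $C(U)$.

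With finite coefficients, the cohomology of the limit is the ultraproduct of the cohomology groups at level $m$, which have bounded order. Hence exact sequences and Poitou--Tate duality pass to the limit. Classes in degree $1$ with coefficients of finite length are represented by admissible cocycles.

If $z$ satisfies (G1), or if $U\in\cV$, then $U_z$ and $U_z^*(1)$ have no invariants. So over $R_z$ each complex is given by a square matrix in degrees $1$ and $2$. The determinants define elements $\sA^S(U),\sA(U)\in R$ up to units, and $\sA^S(U)=\cP_S(U)\sA(U)$. Let $Q^-$ be $Q$ without $\bq_r$. Comparing the relaxed and unramified conditions at $\bq_r$, we get, up to a unit,
\begin{equation}\label{euler}
\sA_Q(U)|_{X_r=0}=\det(1-\phi_{\bq_r}\mid U_\Psi)|_{X_r=0}\cdot\sA_{Q^-}(U).
\end{equation}
The Euler factor is non-zero by the definition of a family. For $U\in\cV$, all this applies also to the lists $(\bq_1)$ and $\emptyset$, the Euler factor at $\bq_1$ being non-zero by Lemma \ref{gstar}.

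\begin{lem}\label{char}
The element $\sA_\emptyset(\rho_\pi)$ generates $\ch X(\pi)$ in $\Lambda[1/p]$.
\end{lem}
\begin{proof}
Use coefficients in the Pontryagin dual of $\Lambda$. By Shapiro's lemma, $\sA_\emptyset(\rho_\pi)$ generates the characteristic ideal of the dual of the extended Selmer group of $A$ over $F_\infty$. Ignore groups of finite exponent, and let $\Sel'$ be the Selmer group defined with decomposition groups in place of the $I_w$. The extended group differs from $\Sel'$ by the kernels of $\Frob_w-1$ on $(A/A_v^+)^{I_w}$ for $w|p$. The group $\Sel(F_\infty,A)$ differs from $\Sel'$ by a subgroup of the cokernels. So all three are cotorsion or none is. If they are, the global-to-local map has cokernel of finite exponent by Poitou--Tate duality, so the whole cokernels occur. Kernels and cokernels have the same characteristic ideal.
\end{proof}

\subsection{$p$-adic $L$-functions}\label{ss:L}
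In this subsection, we define the analytic side. Fix $c_0\geq1$ which bounds the conductor exponents of the characters from which the $\pi_v$, $v|p$, are induced, and such that $p^{c_0}\ge h$.

\begin{prop}\label{padicL}
There are periods $\Omega_\pi^\pm$, indexed by signs, and for each ideal $\ff$ prime to $p$ an $\cO$-valued measure $\mu_{\pi,\ff}$ on $\mathrm{Cl}_F^+(\ff p^\infty)$, with the following properties.
\begin{enumerate}[$(1)$]
\item Let $\lambda$ have finite order and conductor $\ff\prod_{v|p}v^{c_v}$, with all $c_v>c_0$. For $1\le j\le k-1$ and $s=j-\frac{k-1}2$,
\[
\int\lambda\cN^{1-j}d\mu_{\pi,\ff}=\mathfrak t\cdot\prod_{\iota}\frac{(j+a_\iota-1)!}{(2\pi i)^j}\prod_{v|p}\mathfrak g(\alpha_v\lambda_v|\cdot|^s)\cdot\frac{L^{(\ff p)}(s,\pi\lambda)}{\Omega_\pi^\pm}.
\]
The sign is that of $\lambda\cN^{1-j}$. The factor $\mathfrak t$ is a product of a sign, a power of an integer prime to $p$, and the Gauss sums of $\lambda$ away from $p$.
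\item Let $\fq\nmid\ff$ be unramified for $\pi$, with $N\fq\equiv1\bmod p^e$. Modulo $p^e$, the image of $\mu_{\pi,\ff\fq}$ is a unit times $\det(1-[\fq]\Frob_\fq\mid\rho_\pi)\,\mu_{\pi,\ff}$.
\item There are nearly ordinary $\pi_m$ of weight $(k_m+2a_\iota)$, with $k_m>6$ and $k_m\equiv k\bmod2(p-1)p^m$, having the same tame level, central character and $c_0$ as $\pi$. Their normalized Hecke eigenvalues are congruent modulo $p^m$ to those of $\pi$, and $\mu_{\pi_m,\ff}\equiv\mu_{\pi,\ff}\bmod p^m$ for all $\ff$.
\end{enumerate}
\end{prop}
\begin{proof}
Parts (1) and (2) are the standard properties of modular symbols (\cite{Man}, \cite{Dim}, \cite[\S\S3--4]{BDJ}). In (3) only the uniformity in $\ff$ needs comment. The ordinary refinement is non-critical. By \cite[\S2]{BDJ} (see also \cite{Ber--Han}), the eigenclass of each sign therefore extends to an eigenclass in overconvergent cohomology over a closed disc of weights $(k'+2a_\iota)$. After scaling, it is represented by a cocycle with values in the unit ball. The measure of a ray class modulo $\ff p^c$ is obtained by evaluating this cocycle on an integral cycle and dividing by a power of the $U_p$-eigenvalue, which is a unit. So it is an analytic function of $k'$ bounded by $1$, for all $\ff$ and $c$. It remains to take $k_m$ close enough to $k$.
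\end{proof}

We define $\sL_p(\pi)$ as the image of $\mu_{\pi,1}$ in $\Lambda$. For $V=\rho_{\pi\eta}\,y\in\cV$, we put
\[
\sL(V)=\lim_m\int y\Psi_m\,d\mu_{\pi\eta,\,\fq_{1,m}\cdots\fq_{r,m}}\in R,\qquad\sL^S(V)=\cP_S(V)\sL(V).
\]
By (2), the relation \eqref{euler} holds for $\sL(V)$ too. By (1), we may also compute $\sL^S(V)$, up to a unit of $R$, by integrating $\eta y\Psi_m$ against the measures of $\pi$ and removing the remaining Euler factors at $S$.

\begin{lem}\label{FH}
Let $V\in\cV$. There is a quadratic character $\eta$, with prescribed components at finitely many places, such that $\sL(V\eta)\ne0$ for $Q=\emptyset$, and hence for every family.
\end{lem}
\begin{proof}
We may assume $V=\rho_\pi$. Let $\lambda$ be a character of $\Gamma$ of large finite order. If $k\ge3$, take $j=k-1$ in Proposition \ref{padicL} (1). Then $s\ge1$, so the $L$-value is non-zero for every $\eta$. If $k=2$, note that $\pi\lambda$ is not self-contragredient. By \cite[Theorem A]{Fri--Hof}, such a representation has a quadratic twist with prescribed local components and non-zero central value.
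\end{proof}

\subsection{Choice of auxiliary primes}
In this subsection, we prove the proposition on which Steps 2 and 3 rest.

\begin{prop}\label{aux}
Let $z$ be a point of a family $Q$ which is good for $\cS$, and let $U\in\cS$. Let $g_0\in G_F\cap\bG^0$ act trivially on $U$ and be killed by every $\ell_\bq$. Then there is a family $Q'=(Q,\br_0,\dots,\br_d)$, with ring $R'$ and new variables $Y_0,\dots,Y_d$, such that the following hold for $z'=(z,0)$ and $\fp=(Y_0,\dots,Y_d)$.
\begin{enumerate}[$(1)$]
\item The Euler factor of each $U'\in\cS$ at $\br_0$ is a unit at $z'$.
\item Modulo $(Y_1,\dots,Y_d)$, the Euler factor of $U'$ at $\br_i$, $i\ge1$, is $\det(1-(1+Y_0)^{he(U')}g_0\mid U')$.
\item $\sA_{Q'}(U)\neq0$, and each of its prime factors in $R'_{z'}$ lies in $\fp$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\tau=\tau_\bq$ as in (G1), and let $\br_0$ realize $\tau$. Since $\tau$ acts on each $U'_z$ by a scalar of infinite order, (1) holds. Let $\mathcal H$ and $\mathcal H^*$ be the Selmer group of $U_z$ and the dual Selmer group of $U_z^*(1)$ for $(Q,\br_0)$. By (G2), (G3) and (1), they are $H^1$ and the dual of $H^2$ of $C(U)$ at $z$. So they have the same dimension $d$.

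Let $\mathbf N\subset\bG^0$ be the common kernel of $\Psi$, $\ell_{\br_0}$ and the members of $\cS$. The element $\tau$ is central in $\bG/\mathbf N$, and it acts on $U_z$ and $U_z^*(1)$ by mutually inverse scalars of infinite order. Hence these two absolutely irreducible representations are not isomorphic, and their cohomology classes restrict injectively to $\mathbf N$. It follows that the image of $\mathbf N$ in $\Hom(\mathcal H,U_z)\oplus\Hom(\mathcal H^*,U_z^*(1))$ spans this space. Being a subgroup, the image is Zariski dense. So there are $g_1,\dots,g_d\in g_0\tau_{\br_0}\mathbf N$ such that the pairing
\begin{equation}\label{height}
(c,c^*)\longmapsto\sum_{i=1}^d\langle c(g_i),c^*(g_i)\rangle
\end{equation}
on $\mathcal H\times\mathcal H^*$ is perfect. Let $\br_i$ realize $g_i$. Then (2) holds. Write $\phi_i,\tau_i$ for $\phi_{\br_i},\tau_{\br_i}$.

For $s\in\Z$, put $\ell=\ell_{\br_0}+s\sum_{i\ge1}\ell_{\br_i}$. Then $\ell(\tau_i)=sh$ and $\ell(\phi_i)=h+sb_i$, with $b_i$ independent of $s$. We claim that, for some $s$, no non-zero class $c$ in the Selmer group of $U_z$ for $Q'$ satisfies
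\begin{equation}\label{transverse}
\ell(\tau_i)c(\phi_i)=\ell(\phi_i)c(\tau_i)\qquad(1\le i\le d).
\end{equation}
Otherwise this linear system has a formal solution $c_{(0)}+sc_{(1)}+\cdots$ with $c_{(0)}\ne0$. Comparing coefficients gives $c_{(0)}(\tau_i)=0$ and $c_{(1)}(\tau_i)=c_{(0)}(\phi_i)$. Thus $c_{(0)}\in\mathcal H$. Global reciprocity gives $\sum_i\langle c_{(1)}(\tau_i),c^*(\phi_i)\rangle=0$ for all $c^*\in\mathcal H^*$. This contradicts the perfectness of \eqref{height}.

Fix such an $s$. Substitute $Y_0=Y$ and $1+Y_i=(1+Y)^s$ for $i\geq1$, and complete at $z'$. We show that $\sA_{Q'}(U)$ becomes a unit times a power of $Y$. If not, there is a formal arc through $z'$ on which $\sA_{Q'}(U)$ vanishes and $Y$ does not. Over the arc, the square matrix defining $C(U)$ kills a primitive vector. Modulo any power of the parameter, this gives a cocycle $\tilde c$ whose class $c$ at $z'$ is non-zero. The elements $\phi_i$ and $\tau_i$ act through $(1+Y)^{e(U)\ell}$. They commute in the limit, because $\cN(\phi_i)=1$. So $(\tau_i-1)\tilde c(\phi_i)=(\phi_i-1)\tilde c(\tau_i)$. Dividing by $Y$ gives \eqref{transverse}, a contradiction.

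Hence each prime factor of $\sA_{Q'}(U)$ in $R'_{z'}$ becomes divisible by $Y$. This proves (3).
\end{proof}

Call a \emph{monomial} any product of elements $\sA(U)$, $\sL(V)$, $\cP_S(U)$. Once we know that $\sA(V)$ divides $\sL(V)$, we also allow the quotients $u(V)=\sL(V)/\sA(V)$, which satisfy \eqref{euler} with no Euler factor.

\begin{lem}\label{descent}
In Proposition \ref{aux}, let $a,b$ be monomials in members of $\cS$, with $a_Q\ne0$. If $a_{Q'}$ divides $b_{Q'}$ in $R'_{z'}$, then $a_Q$ divides $b_Q$ in $R_z$.
\end{lem}
\begin{proof}
Put $Y_1=\dots=Y_d=0$. By \eqref{euler} and (2), $a$ divides $Y_0^Nb$ for the family $(Q,\br_0)$ and some $N$. By (1), $Y_0$ does not divide $a$, so $a$ divides $b$. Now put $Y_0=0$ and use (1) again.
\end{proof}

\section{Klingen Eisenstein series}\label{s:Eis}

Let $K/F$ be a CM quadratic extension with character $\epsilon$. We call $\epsilon$ \emph{allowable} if all $v|p$ split in $K$ and $\rho_\pi|_{G_K}$ is absolutely irreducible. The second condition holds if $K$ ramifies at a prime where $\rho_\pi$ does not. In \S\ref{s:Eis} and \S\ref{s:cong}, we fix an allowable $\epsilon$, a $p$-ordinary CM type, and a family $Q$. We assume that $S$ contains the primes above $2$ and all primes $v\nmid p$ ramified in $F/\Q$, in $K/F$, or in $\pi$.

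In this section we fix $m$, and write $\pi,k,\Sigma$ for $\pi_m,k_m,\Sigma_m$. Let $\lambda$ run over the characters of $\Delta_m$ all of whose components have order $>p^{c_0}$. Each $\lambda$ ramifies at all $\fq_{i,m}$ and has conductor exponent $c_v>c_0$ at $v|p$. Let $R_m$ be the image of $\cO[\Delta_m]$ in $\prod_\lambda\overline\Z_p$, and put $\overline R_m=R_m\otimes_\cO\overline\Z_p$. The kernels of $R^\circ\to R_m$ tend to $0$.

\subsection{An average of Fourier coefficients}
In this subsection, we define the Eisenstein series and unfold its period.

Let $G=\{g\in\GL_4(K):g\mat01{-1}0g^*=\nu(g)\mat01{-1}0\}$, a group over $F$. For hermitian $X$ and $D\in\GL_2(K)$, put
\[
\sn(X)=\mat1X01,\qquad\bar\sn(X)=\mat10X1,\qquad\sm(D,\nu)=\diag(\nu D^{*-1},D).
\]
The elements $\sm(D,\nu)$ and $\sn(X)$ form groups $M$ and $N$. We put
\[
\st(\nu)=\sm(1,\nu),\qquad\su(x)=\sm(\mat10x1,1),\qquad\sn(x,y)=\sn\mat0{\bar x}xy.
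\]
Let $\sw$ be $\mat0{-1}10$ in the coordinates $2,4$. Let $E_{ij}$ be the matrix units, and $\fO_v$ the ring of integers of $K\otimes F_v$. Let $G(C)$ be the principal congruence subgroup of level $\varpi_v^C$.

Let $P$ be the group of elements with last row $(0,0,0,d)$. The block of such an element $b$ in the coordinates $1,3$ has the form $aA$, with $a\in K^\times$ and $A\in\GL_2(F)$. Put $\sigma=\pi\lambda\epsilon|\cdot|^{(k-3)/2}$, with central character $\omega$. Choose a Hecke character $\xi=\xi_0\cdot(\lambda\circ N_{K/F})$ of $K$ extending $\omega$, unramified outside $\Sigma$, with $\xi_\iota(z)=\bar z^k(z\bar z)^{-3/2}$. Indeed, any extension unramified outside $\Sigma$ can be corrected at infinity by a character of $z/\bar z$ ramified only at $p$. Using powers of one such character, we arrange that the $p$-adic avatar of $\xi_0|\cdot|_K^{3/2}$ takes values in $\cO$ for all $m$.

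Let $\mathcal I_v$ be the space of smooth functions $\Phi$ from $G(F_v)$ to the Whittaker model of $\sigma_v$ such that
\[
\Phi(bg)=\xi(a/\bar d)\,|\nu(b)/d\bar d|^{3/2}\,\sigma_v(A)\Phi(g)\qquad(b\in P).
\]
We write $W(g)=\Phi(g)(1)$. The decomposition $\mat0{-1}1y=\mat1{-1/y}01\mat{1/y}00y\mat10{1/y}1$ and the relation $\sw\sn(x,0)=\su(x)\sw$ give
\begin{equation}\label{bruhat}
W(\st(\nu)\sw\sn(xy,y)g)=\frac{\be(-\nu yx\bar x)}{\omega(y)|y|^3}\,W(\st(\nu)\su(x)\bar\sn(E_{22}/y)g).
\end{equation}

At a real place $\iota$ we take the holomorphic vector-valued section. It is supported on $\nu>0$, where for $g=\mat**CD$, $j=iC+D$ and $j'=iC^*+D^*$ it is given by
\[
W(g)=\nu^k\det(j)^{-k}\,(\nu j^{-1}E_{11}j'^{-1})^{\otimes a_\iota}\,\be((g\cdot i)_{11}).
\]
Since $k>6$, the Eisenstein series $E$ of $\otimes\Phi_v$ converges absolutely and is holomorphic. Its weight is the representation $\kappa$ of $M$ generated by $v_0=\otimes_\iota E_{11}^{\otimes a_\iota}$. Here $\sm(D,\nu)$ acts on matrices by $Y\mapsto\nu^{-1}DYD^*$, and each factor $\iota$ is twisted by $(\det D/\nu)^k$. The group $M\cap P$ acts on $v_0$ by a character $\kappa_0$. We write $\tr$ for the product of the traces on $\kappa$.

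Let $H\subset M$ be the group of matrices $\diag(D,D)$ with $D=\mat{\bar b}{-\bar a}ab$, and let $T=H\cap P\simeq K^\times$. Thus $H$ is the multiplicative group of a totally definite quaternion algebra, and $\tr$ is $H$-invariant. Let $h_x\in H$ be the element with $(a,b)=(x,1)$. Its similitude is $\nu_x=1+x\bar x$.

The group $MN$ has two orbits on $P(F)\backslash G(F)$. The closed one contributes only to singular Fourier coefficients. Since $H(F)$ acts transitively on $\mathbb P^1(K)$, the open one is represented by the elements $\sw\sn(x,y)\delta$ with $\delta\in T(F)\backslash H(F)$. So the Fourier coefficient $E_1$ of index $1_2$ satisfies
\[
E_1(g)=\sum_{\delta\in T(F)\backslash H(F)}\prod_vJ_v(\delta g),\qquad J_v(g)=\iint W(\sw\sn(x,y)g)\be(-y)\,dx\,dy.
\]
Each $J_v$ is left $T$-invariant. Hence
\begin{equation}\label{unfold}
\int_{\A_F^\times H(F)\backslash H(\A_F)}\tr E_1(h)\,dh=c_K\prod_vZ_v,\qquad Z_v=\int_{T(F_v)\backslash H(F_v)}J_v(h)\,dh,
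\end{equation}
where $Z_\iota=\tr J_\iota(1)$ at a real place. We give volume $1$ to $T(\fo_v)$ and to a subgroup $H_v^0$. This is $H(\fo_v)$ for $v\notin\Sigma$, and $T(\fo_v)(H\cap G(C))$ for finite $v\in\Sigma$. Here $C$ is large and independent of $\lambda$. The volume $c_K\in\Q^\times$ depends only on $K$.

\subsection{Local integrals}
In this subsection, we choose the finite sections and compute each $Z_v$. We often drop $v$ from the notation.

\begin{lem}\label{arch}
We have $Z_\iota=\dfrac{(-2\pi i)^{k-1}e^{-4\pi}}{i\,(k-3)!\,(k+a_\iota-2)}$.
\end{lem}
\begin{proof}
Put $a=a_\iota$ and $\tau=y+i$. By definition,
\[
Z_\iota=e^{-2\pi}\iint\tau^{-k}(1+x\bar x/\tau^2)^a\,\be(-x\bar x/\tau-y)\,dx\,dy.
\]
We have $\int(x\bar x)^j\be(-x\bar x/\tau)dx=j!\,\tau^{j+1}/i(2\pi i)^j$ and $\int\tau^{-l}\be(-y)dy=(-2\pi i)^le^{-2\pi}/(l-1)!$. It remains to note that
\[
\sum_j\binom aj\frac{(-1)^jj!}{(k-2+j)!}=\frac1{(k-3)!}\int_0^1(1-t)^{a+k-3}dt.\qedhere
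\]
\end{proof}

For $v\notin\Sigma$, we take the spherical section with $W(1)=1$.

\begin{lem}\label{unr}
For $v\notin\Sigma$, we have $Z_v=L(0,\sigma_v)/L(1,\sigma_v\epsilon_v)L(1,\omega_v)$.
\end{lem}
\begin{proof}
Write $\omega,\epsilon$ for their values at $\varpi$. Let $b_i$ be the $i$-th complete symmetric function of the Satake parameters of $\sigma_v$, with $b_i=0$ for $i<0$. Put $x_0=0$, and for $i\ge1$ choose $x_i\in\fO^\times$ such that $\nu_i=\nu_{x_i}$ has valuation $i$. The $h_{x_i}$ represent $T\backslash H/H(\fo)$. The volume of the $i$-th double coset is $[\fO^\times:(\fo+\varpi^i\fO)^\times]$, which is $q^i(1-\epsilon/q)$ for $i\ge1$. From $\mat1{-\bar x}x1=\mat10x{\nu_x}\mat1{-\bar x}01$ we get
\[
J(h_{x_i})=q^i\iint W(\st(\nu_i)\sw\sn(x,y))\,\be(\Tr(\bar x_ix)-y)\,dx\,dy.
\]
If $[\fO+x\fO:\fO]=q^e$, the Iwasawa decomposition gives
\[
W(\st(\nu_i)\su(x))=q^{-2i}(\omega/q)^eb_{i-e}.
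\]

Let $i\ge1$. For $y\in\fo$, the integral over $x$ is a combination of Ramanujan sums over $\fO$ at a unit. So this range contributes
\begin{equation}\label{Ji}
q^{-i}\big(b_i-(1+\epsilon)(\omega/q)b_{i-1}+\epsilon(\omega/q)^2b_{i-2}\big).
\end{equation}
For $y\notin\fo$, we replace $x$ by $xy$ and use \eqref{bruhat}. The phase becomes $\be(-y(\nu_ix\bar x-\Tr(\bar x_ix)+1))$. On the support, $\nu_ix$ is integral of non-unit norm, so $\nu_ix-x_i\notin\varpi\fO$. Translating $x$ by $(\varpi y)^{-1}\fO$ shows that this range contributes $0$.

For $i=0$ the support is $x\in\fO$. The same substitution and the Gauss sum of the norm form give $J(1)=1-\epsilon\omega/q^2$. Put $L=\sum b_i=(1-b_1+\omega)^{-1}$. Summing \eqref{Ji}, we obtain
\begin{align*}
Z_v&=1-\epsilon\omega/q^2+(1-\epsilon/q)\big((1-\omega/q)(1-\epsilon\omega/q)L-1\big)\\
&=L\,(1-\omega/q)(1-\epsilon b_1/q+\omega/q^2).\qedhere
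\end{align*}
\end{proof}

For finite $v\in\Sigma$ not above $p$, let $\Phi$ be supported on $P\sw G(C)$ and fixed by $G(C)$, with $\Phi(\sw)$ the vector whose Kirillov function is $1_{\fo^\times}$. It is fixed by $H_v^0$. The last row shows that $\sw\sn(x,y)h$ is in the support only if $h\in TH_v^0$, and for $h=1$ exactly when $x\equiv y\equiv0\bmod\varpi^C$. Hence
\begin{equation}\label{bad}
Z_v=\mathrm{vol}(\varpi^C\fO\times\varpi^C\fo),\ \text{a $p$-adic unit independent of $\lambda$}.
\end{equation}

Now let $v|p$ and $c=c_v$. Put $\mu_1=\alpha_v\lambda_v|\cdot|^{(k-3)/2}$. Let $W_0\in\sigma_v$ have Kirillov function $\mu_1|\cdot|^{1/2}1_\fo$. It is an eigenvector for the upper triangular matrices in $\GL_2(\fo)$, and it is fixed by $\mat10{\varpi^{c_0}\fo}1$. Define a character of $M\cap P$ by
\[
\mu\big(\sm(\mat{d_1}*0{d_2},\nu)\big)=(\mu_1|\cdot|^{1/2})(\nu/d_1\bar d_1)\;\xi(d_1/\bar d_2)\,|\nu/d_2\bar d_2|^{3/2}.
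\]
Near ordinarity and the infinity type of $\xi$ show that \emph{$\mu/\kappa_0$ takes unit values}.

The Jacquet module $(\mathcal I_v)_N$ has a quotient given by restriction to $M$. By the geometric lemma, $\st(\fo^\times)$ acts on the kernel through $1$ and the inverses of the two characters inducing $\sigma_v$. None of these is $\mu_1|_{\fo^\times}$, since $c>c_0$. The two inducing characters are distinct, having different slopes. So the part of $(\mathcal I_v)_N$ on which $\st(F_v^\times)$ acts by $\mu$ is the unnormalized induction $\mathrm{Ind}_{M\cap P}^M\mu$.

Let $\Av$ be the average over $N(\fo)$. Each $\varphi$ in this induction has a canonical lift $\tilde\varphi\in\mathcal I_v^{N(\fo)}$ in the sense of Casselman. It is an eigenvector of $\Av\circ\st(\varpi)$. For $g\in M(\fo)$, its function $W$ therefore satisfies $W(\st(b)g)=1_\fo(b)\varphi(\st(b)g)$. Let $\varphi_j$ be supported on $(M\cap P)\su(\varpi^j\fO)$, and equal to $1$ on $\su(\varpi^j\fO)$. Then $\tilde\varphi_C$ is fixed by $H_v^0$.

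\begin{lem}\label{atp}
We have $Z_v(\tilde\varphi_C)=\pm q^{-c}\mathfrak g(\omega_v^{-1})$.
\end{lem}
\begin{proof}
Let $\Phi$ be supported on $PG(C)$ and fixed by $G(C)$, with $\Phi(1)=W_0$. It is fixed by $N(\fo)$, and $\st(\fo^\times)$ acts on it by $\mu_1$. So its image in the Jacquet module is $\varphi_C$. For large $l$ we therefore have $\mu(\st(\varpi^l))Z_v(\tilde\varphi_C)=Z_v(\st(\varpi^l)\Phi)$.

We apply \eqref{bruhat}, and write $\su(x)=\sm(\mat{\nu_x}{-\bar x}01,\nu_x)^{-1}h_x$. Then we replace $h$ by $h_x^{-1}h$ and $y$ by $y/\nu_x$. With $Y=\varpi^ly^{-1}\mat{x\bar x}{-\bar x}{-x}1$, this gives
\[
Z_v(\st(\varpi^l)\Phi)=q^{-3l/2}\iiint\frac{\be(-y)}{\omega(y)|\nu_x|^{3/2}}\,\Phi(\bar\sn(Y)h)\mat{\varpi^l\nu_x}001\,dx\,\frac{dy}{|y|}\,dh.
\]
The last row forces $h\in TH_v^0$, so we may put $h=1$. The support is then $Y_{21}\equiv Y_{22}\equiv0\bmod\varpi^C$, and on it the value of $\Phi$ above is $W_0\mat{\varpi^l\nu_x}0{Y_{11}}1$. Write $x=(x_1,x_2)\in F_v^2$.

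Consider first the region $|Y_{11}|\ge q^{-c_0}$. There $|x_1|,|x_2|\ge q^{C-c_0}$, so $|x\bar x|\ge q^C$. We use
\[
\mat a0{Y_{11}}1=\mat1{a/Y_{11}}01\mat0{-a/Y_{11}}{Y_{11}}1,\qquad a=\varpi^l\nu_x.
\]
The total phase becomes $\be(y/x\bar x)$. For $s\in1+\varpi^{c_0}\fo$, the substitution $(x_1,y)\mapsto(sx_1,sy)$ preserves this phase and $Y_{11}$. It multiplies $a$ by $s$ modulo $1+\varpi^C\fo$, and hence multiplies the value of $W_0$ at the last matrix by $\lambda(s)$. Since $\omega(s)=\lambda(s)^2$, the integrand is multiplied by $\lambda(s)^{-1}$. So this region contributes $0$.

In the remaining region we may replace $Y_{11}$ by $0$. The integral over $y$ then selects $v(y)=-c$ and gives $\pm\mathfrak g(\omega^{-1})$. What remains is $\mu(\st(\varpi^l))$ times
\[
\int\mu_1(1+x_1x_2)|1+x_1x_2|^{-1}dx_1dx_2\quad\text{over}\quad x_i\in\varpi^{C-c-l}\fo,\ x_1x_2\in\varpi^{-l}\fo.
\]
The integral of $\mu_1(1+t)|1+t|^{-1}$ over $\varpi^j\fo$ is $q^{-j}$ for $j\ge c$, and $0$ otherwise. Putting $t=x_1x_2$, we get $(1-q^{-1})\sum_{j\ge c}q^{-j}=q^{-c}$.
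\end{proof}

\subsection{Integrality}\label{ss:int}
In this subsection, we bound the denominator of the Eisenstein series from below.

Let $\cM$ be the space of holomorphic forms of weight $\kappa$ and of the above tame level which are fixed by $N_0=N(\fo_p)\su(\fO_p)$. Let $c(\beta,g)$ be the Fourier coefficients of the classical form attached to a finite adele $g$. For $g_p\in M(F_p)$, put $c^*(\beta,g)=\kappa(g_p)^{-1}c(\beta,g)$. Left translation by elements of $M(F)$ with totally positive similitude permutes these vectors.

Fix an algebraic lattice in $\kappa$ containing $v_0$. Let $\cM^\circ$ (resp.\ $\cM'$) consist of the forms for which $c^*(\beta,g)$ is integral over $\overline\Z_p$ for all $\beta$ (resp.\ all singular $\beta$) and all such $g$. By weak approximation it is enough to test $g_p\in M(\fo_p)$. For a diagonal $\gamma\in M(F_p)$ with $\gamma N_0\gamma^{-1}\subset N_0$, Hida's normalized operator is
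\[
U_\gamma=\kappa_0(\gamma)^{-1}\Av\circ\sum_uu\gamma,\qquad u\in\su(\fO_p)/\gamma\su(\fO_p)\gamma^{-1}.
\]

Let $E_\lambda$ be the Eisenstein series with the sections $\tilde\varphi_0$ at $v|p$. It is an eigenform of $U_\gamma$ with the unit eigenvalue $\mu(\gamma)/\kappa_0(\gamma)$. We regard $\mathbf E=(E_\lambda)_\lambda$ as an element of $\cM\otimes_\cO R_m$. Put
\[
V_m=\rho_{\pi_m}\cN^{2-k_m}\Psi_m,\qquad V_m'=V_m\epsilon\cN,\qquad\theta_m=\det V_m.
\]
Let $L_m,L'_m\in R_m$ be the integrals of $\cN^{2-k_m}\Psi_m$ and $\epsilon\cN^{3-k_m}\Psi_m$ against the measures of $\pi_m$, with the Euler factors at $S$ removed.

\begin{prop}\label{denom}
We have $\mathbf E\in\cM'\otimes R_m$. There is an integer $c_1\neq0$, independent of $m$, such that if $b\in R_m$ and $b\mathbf E\in\cM^\circ\otimes R_m$, then
\[
c_1\,\big((1+X_i)^{2h}-1\big)\,b\,L'_m\in L_m\,\cP_S(\theta_m)R_m\qquad(i=1,2).
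\]
\end{prop}
\begin{proof}
For the first assertion it suffices to consider $\beta=\diag(b,0)$ with $b\gg0$ and $g_p\in M(\fo_p)$. The constant term of $E_\lambda$ along $P$ is the inducing section, so
\[
c^*(\beta,g)=\kappa_0(\st(b))^{-1}\prod_{v\nmid\infty}W_v(\st(b)g_v)\cdot\kappa(g_p)^{-1}v_0.
\]
For $v\nmid p$, the Whittaker functions of $\pi_v$ that we use take $p$-integral values, by the $q$-expansion principle for Hilbert modular forms. At $p$ we use that $\mu/\kappa_0$ takes unit values. So $c^*(\beta,g)$ is an integral vector independent of $\lambda$, times the value of $\lambda$ at an idele. This proves the first assertion.

Choose $\gamma$ as above with $\gamma\su(\fO_p)\gamma^{-1}=\su(p^C\fO_p)$. Then $\Av(\gamma\tilde\varphi_0)=\mu(\gamma)\tilde\varphi_C$, and $\kappa_0(\gamma)^{-1}\kappa(\gamma)$ preserves the lattice. Consider the left side of \eqref{unfold} for the sections $\tilde\varphi_C$, without its factors $e^{-4\pi}$. It is a finite sum of terms $\mu(\gamma)^{-1}\tr c(1_2,h\gamma)$ for $E_\lambda$, and we may take $h_p\in H_p^0$. Each term is divided by the order of a finite subgroup of $H(F)/F^\times$, and these orders are bounded. Hence $c_1b\prod_vZ_v\in\overline R_m$, with the same factors omitted.

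Write $\doteq$ for equality up to a unit of $\overline R_m$. Gauss sums away from $p$ are such units. The functional equation for $\omega$ reads
\[
\prod_\iota\frac{(k-3)!}{(2\pi)^{k-2}}\cdot L^\Sigma(1,\omega)\doteq\prod_{v|p}\mathfrak g(\omega_v^{-1})\cdot\cP_S(\theta_m)L(0,\omega^{-1}).
\]
The characters defining $L_m$ and $L'_m$ have the same sign, so the periods cancel in Proposition \ref{padicL} (1). We get
\[
\frac{L'_m}{L_m}\doteq\prod_\iota\frac{2\pi}{k+a_\iota-2}\prod_{v|p}q_v^{-c_v}\cdot\frac{L^\Sigma(0,\sigma)}{L^\Sigma(1,\sigma\epsilon)}.
\]
Lemmas \ref{arch}--\ref{atp} and \eqref{bad} now give
\[
\prod_vZ_v\doteq\frac{L'_m}{L_m\,\cP_S(\theta_m)\,L(0,\omega^{-1})}.
\]
By Deligne--Ribet \cite{Del--Ri}, smoothing with an inertia element at $\fq_{i,m}$, the values $((1+X_i)^{2h}-1)L(0,\omega^{-1})$ form an element of $R_m$. This proves the assertion over $\overline R_m$, which is faithfully flat over $R_m$.
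\end{proof}

\section{Congruences with cusp forms}\label{s:cong}

\subsection{Hecke algebras and Galois representations}
In this subsection, we recall two known results on $\mathrm U(2,2)$ and apply them to $\mathbf E$. A form on $G$ is determined by the restrictions of finitely many of its translates to the unitary group. The Hecke operators we use are the $U_\gamma$ and the spherical operators of the unitary group at split primes outside $\Sigma_m$.

(A) \emph{Hida theory} (\cite{Hida02}, \cite[Chapter 8]{Hida04}; see also \cite{EHLS}). By the $q$-expansion principle, $\cM'/\cM^\circ$ embeds Hecke-equivariantly in the cusp forms on the Igusa tower with $p$-power torsion coefficients. The ordinary part of the latter is a discrete module over Hida's compact cuspidal Hecke algebra. The eigensystems of classical ordinary holomorphic cusp forms of regular weight separate the elements of this algebra.

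(B) \emph{Galois representations.} Such a classical form has a base change to $\GL_4(\A_K)$ which is an isobaric sum of conjugate self-dual cuspidal representations (\cite[Corollaire 5.3]{Lab}, and \cite{Ski} if $F=\Q$). So it has a semisimple representation $\varrho:G_{K,\Sigma_m}\to\GL_4(\overline\Q_p)$ with $\varrho^c\simeq\varrho^*\cN^3$ (\cite{Shin}, \cite{Che--Har}). At $w|p$, it is upper triangular with diagonal characters $\chi_1,\dots,\chi_4$ of decreasing weights, given by the eigenvalues of the $U_\gamma$ \cite[Theorem 2.4]{Tho}.

The use of the exterior square in the next lemma is borrowed from work of D.\,Ramakrishnan and of Skinner and Urban on irreducibility.

\begin{lem}\label{selfdual}
Every one-dimensional constituent $\zeta$ of $\varrho$ satisfies $\zeta\zeta^c=\cN^3$.
\end{lem}
\begin{proof}
Otherwise $\zeta$ and $\zeta'=\zeta^{-c}\cN^3$ are distinct algebraic characters occurring in the Galois representation of one cuspidal summand $\Pi$. If $\Pi$ has rank at most $3$, that representation is a sum of characters, contradicting the uniqueness of isobaric decompositions \cite{Jac--Sha}. So $\Pi$ has rank $4$ and $\varrho=\zeta\oplus\zeta'\oplus\varrho_2$. Then
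\[
\wedge^2\varrho\oplus\zeta^2\oplus\zeta'^2\oplus\zeta\zeta'\simeq\varrho\zeta\oplus\varrho\zeta'\oplus\det\varrho_2.
\]
By \cite{Kim}, $\wedge^2\Pi$ is isobaric automorphic. So the left side has at least three cuspidal summands of rank $1$, and the right side has one. This again contradicts \cite{Jac--Sha}.
\end{proof}

The Satake parameters of $E_\lambda$ are those of $\xi^{-c}\otimes(1\boxplus\sigma_K\boxplus\omega_K)$. So its Galois representation is $\zeta_m\otimes(1\oplus V_m\oplus\theta_m)|_{G_K}$, where $\zeta_m:G_K\to R_m^\times$ satisfies $\zeta_m\zeta_m^c=\theta_m^{-1}\cN^3$. The characters $\chi_i$ of an ordinary eigenform are determined by its weight and by the characters inducing its component at $w$, arranged by slope. For $E_\lambda$ they are therefore the local constituents of this representation, in decreasing order of weight. After twisting by $\zeta_m^{-1}$ they are
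\begin{equation}\label{order}
V_m^+,\quad1,\quad\theta_m,\quad V_m^-,
\end{equation}
of weights $1+a_\iota$, $0$, $3-k_m$, $2-k_m-a_\iota$.

Let $J_m\subset R_m$ be the annihilator of the class of $\mathbf E$ in $(\cM'/\cM^\circ)\otimes R_m$. By (A), the eigenvalues of $\mathbf E$ define a continuous homomorphism from Hida's algebra, tensored with $R_m$, to the finite ring $R_m/J_m$. By compactness it factors through finitely many classical eigensystems. If $J_m\ne R_m$, we obtain a reduced local $R_m$-algebra $\mathbb T_m$, finite and flat over $\cO$, and a surjection $\mathbb T_m\to R_m/J_m$.

Each point $x:\mathbb T_m\to\overline\Q_p$ gives a representation $\varrho_x$ as in (B). \emph{From now on we twist the $\varrho_x$ and the $\chi_i$ by $\zeta_m^{-1}$.} Let $\mathcal B_m\subset\prod_xM_4(\overline\Q_p)$ be the $\mathbb T_m$-span of the image of $G_K$. Its trace takes values in $\mathbb T_m$, and reduces to the trace of $1\oplus V_m\oplus\theta_m$. For $g_1,\dots,g_4\in G_w$, we have in $\mathcal B_m$
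\begin{equation}\label{ord}
(g_1-\chi_1(g_1))(g_2-\chi_2(g_2))(g_3-\chi_3(g_3))(g_4-\chi_4(g_4))=0.
\end{equation}

\begin{lem}\label{bounded}
The number of topological generators of the image of $G_K$ in $\mathcal B_m$ is bounded. So is the number of generators of the $\mathbb T_m$-module $\mathcal B_m$.
\end{lem}
\begin{proof}
The residual semisimplification does not depend on $m$ or $x$. Over the field $K'$ which it cuts out, the image is a pro-$p$ group. The dimension of $H^1(G_{K',\Sigma_m},\Z/p)$ is bounded, which gives the first assertion. By Shirshov's height theorem \cite{Row}, $\mathcal B_m$ is spanned by products of boundedly many powers of words of bounded length in the generators. Each word is integral of degree $4$ over $\mathbb T_m$, which gives the second.
\end{proof}

\subsection{The first divisibility}
In this subsection, we pass to the limit and construct Selmer classes.

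\begin{thm}\label{ribet}
Let $V\in\cV$, let $\epsilon$ be allowable, and put $V'=V\epsilon\cN$ and $\theta=\det V$. Let $S$ contain the primes above $2$ and the primes $v\nmid p$ ramified in $F/\Q$, $V$, or $\epsilon$. For every family,
\[
\sL(V)\ \big|\ \sA(V)\,\sA(\theta)\,\sA^S(\theta\epsilon)\,\sA^S(V\epsilon)\,\sL^S(V').
\]
\end{thm}
\begin{proof}
After twisting $\pi$ and translating $X_0$, we may assume that $V=\rho_\pi\cN^{2-k}$. Then $V_m,L_m,L'_m$ tend to $V_\Psi,\sL^S(V),\sL^S(V')$, the last two up to units. Put
\[
J=\{b\in R:b\sL^S(V')\in\sL^S(V)\cP_S(\theta)R\}.
\]
The two elements $(1+X_i)^{2h}-1$ are coprime. So by Proposition \ref{denom}, every limit of elements of the $J_m$ lies in $J$. It suffices to show that
\[
\Theta=\sA^S(V)\sA^S(V\epsilon)\sA^S(\theta)\sA^S(\theta\epsilon)\in J,
\]
since we may then cancel $\cP_S(V)\cP_S(\theta)$. Let $z\supset J$ be a good point, let $N\ge1$, and put $\mathcal D=R/(J+z^N)$. By Krull's theorem it is enough to show that $\Theta=0$ in $\mathcal D$.

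(i) \emph{A generalized matrix algebra.} The ultraproduct of the $\mathbb T_m$ is a reduced $R^\circ$-algebra mapping to $\mathcal D$. Let $\bT$ be its henselization at the inverse image of $z$. It is a reduced local $R_z$-algebra, and $\bT\to\mathcal D$ is surjective. Let $I$ be the kernel. Let $\bB$ be the base change to $\bT$ of the ultraproduct of the $\mathcal B_m$. By Lemma \ref{bounded}, $\bB$ is a finite $\bT$-module, spanned by the ultrapower $\bG_K$ of $G_K$.

The algebra $\bB$ is Cayley--Hamilton. Its residual representation $1\oplus V_z\oplus\theta_z$ is multiplicity free by (G1). By \cite[Theorem 1.4.4]{Bel--Che}, $\bB$ is a generalized matrix algebra. Let $e_1,e_2,e_3$ be idempotents of trace $1$ belonging to the three constituents, and put $B_{ij}=e_i\bB e_j$. By \cite[Proposition 1.5.1]{Bel--Che}, $B_{ij}B_{ji}\subset I$ for $i\neq j$, and the diagonal blocks reduce modulo $I$ to $1$, $V_\Psi$, $\theta_\Psi$.

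(ii) \emph{Selmer classes.} Put
\[
\overline B_2=B_{21}/(IB_{21}+B_{23}B_{31}),\qquad\overline B_3=B_{31}/(IB_{31}+B_{32}B_{21}).
\]
The quotients of $\bB e_1/I\bB e_1$ by $\bB B_{31}$ and by $\bB B_{21}$ are extensions
\[
0\to V_\Psi\otimes\overline B_2\to\mathcal E_2\to\mathcal D\to0,\qquad0\to\theta_\Psi\otimes\overline B_3\to\mathcal E_3\to\mathcal D\to0.
\]
They are generated by $e_1$. Hence no non-zero quotient of $\overline B_i$ splits $\mathcal E_i$.

Their cocycles are admissible and unramified outside the $\Sigma_m$. Indeed, let $\mathcal F$ be the image of $R^\circ$ in $\mathcal D$, taken modulo a power of $p$. Then $\mathbb T_m$ maps to $\mathcal F$ for almost all $m$. By Lemma \ref{bounded}, the ultraproduct of the $\mathcal B_m$, tensored with $\mathcal F$, is the ultraproduct of the rings $\mathcal B_m\otimes\mathcal F$, which have bounded order.

Let $w|p$. By \eqref{order} and (G3), the characters $\chi_1,\dots,\chi_4$ are distinct at $z$, and $\chi_2=1$ in $\mathcal D$. Let $\mathcal E$ be either $\mathcal E_3$ or the quotient of $\mathcal E_2$ by $V_\Psi^+\otimes\overline B_2$. Choose $g_1\in G_w$ such that $g_1-\chi_1(g_1)$ is invertible on $\mathcal E$. Choose $g_3,g_4$ such that $\chi_3(g_3)$ and $\chi_4(g_4)$ differ from $1$ at $z$. By \eqref{ord}, the vector $(g_3-\chi_3(g_3))(g_4-\chi_4(g_4))e_1\in\mathcal E$ is fixed by $G_w$. It maps to a unit of $\mathcal D$, so $\mathcal E$ splits over $G_w$.

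By Shapiro's lemma, $\mathcal E_2$ and $\mathcal E_3$ therefore define classes in $H^1$ of
\[
(C^S(V)\oplus C^S(V\epsilon))\otimes\overline B_2\quad\text{and}\quad(C^S(\theta)\oplus C^S(\theta\epsilon))\otimes\overline B_3.
\]
Let $M_2,M_3$ be the square matrices over $R_z$ which represent these two sums of complexes, so that $\Theta=\det M_2\det M_3$. The classes are column vectors over $\overline B_i$ killed by $M_i$. Their entries generate $\overline B_i$, because no non-zero quotient splits $\mathcal E_i$.

(iii) \emph{A determinant.} Lift these vectors to vectors $\mathbf x_i$ over $B_{i1}$. By Nakayama's lemma, their entries generate $(1-e_1)\bB e_1$ over $(1-e_1)\bB(1-e_1)$. So we have a relation
\[
\begin{pmatrix}M_2+N_{22}&N_{23}\\N_{32}&M_3+N_{33}\end{pmatrix}\begin{pmatrix}\mathbf x_2\\\mathbf x_3\end{pmatrix}=0,
\]
where $N_{ii}$ has entries in $I$, and $N_{ij}$ has entries in $B_{ij}$ for $i\ne j$. Each term of the determinant has as many factors in $B_{23}$ as in $B_{32}$. Multiplying these in pairs, we get an element $\Theta'\in\bT$ with $\Theta'\equiv\Theta\bmod I$. It remains to show that $\Theta'$ lies in every minimal prime $\mathfrak P$ of the reduced ring $\bT$.

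By flatness, $\mathfrak P$ lies over a minimal prime of the ultraproduct of the $\mathbb T_m$. That prime is contracted from the ultraproduct of the rings $\prod_x\overline\Q_p$, so it comes from an ultrafilter on the pairs $(m,x)$. We obtain an algebraically closed field $\Omega\supset\bT/\mathfrak P$ and a representation $\bB\to M_4(\Omega)$, which is a scalar extension of an ultraproduct of the $\varrho_x$.

Suppose that $\Theta'\ne0$ in $\Omega$. Then $\mathbf x_2$ and $\mathbf x_3$ map to $0$. So $\bG_K$ preserves the line $e_1\Omega^4$, and acts on it by $\zeta(g)=\tr(e_1g)$, which is $1$ at $z$. By (G1) there is $g\in\bG_K$ with $\zeta(g)\zeta(g^c)\ne\theta(g)$ in $\Omega$. Consider $g$, $g^c$ and the boundedly many generators of Lemma \ref{bounded}. They have a common eigenvector whose eigenvalues satisfy this inequality. This is a first-order statement about an algebraically closed field. By \L o\'s's theorem it holds for some $\varrho_x$, which contradicts Lemma \ref{selfdual}.
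\end{proof}

\section{Equality between the characteristic ideals}\label{s:proof}

\subsection{The opposite divisibility}
In this subsection, we carry out Step 2. We call a family \emph{large} if $\sA(U)\neq0$ and $\sL(V)\ne0$ for the finitely many $U$ and $V$ under discussion. By \eqref{euler}, an extension of a large family is large.

\begin{lem}\label{large}
Every family has a large extension.
\end{lem}
\begin{proof}
Proposition \ref{aux} with $g_0=1$ makes any given $\sA(U)$ non-zero. Given $V$, Lemma \ref{FH} provides an allowable $\epsilon$ with $\sL(V')\ne0$. Once the four algebraic factors in Theorem \ref{ribet} are non-zero, so is $\sL(V)$.
\end{proof}

\begin{lem}\label{remove}
Let $a,b$ be monomials such that $a\mid\sA(U)b$ for all large families. Suppose either that $a=\sL(V)$ and $U$ is a character, or that $a=u(V)$. Then $a\mid b$ for all large families.
\end{lem}
\begin{proof}
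Let $z$ be a good point of a large family. Apply Proposition \ref{aux} to $U$, with $g_0=g_*$ in the first case and $g_0=1$ in the second. In the first case the new Euler factors of $V$ do not lie in $\fp$, by Lemma \ref{gstar}. In the second case there are none. So $a_{Q'}\notin\fp$. By Proposition \ref{aux} (3), $a_{Q'}$ is prime to $\sA_{Q'}(U)$ at $z'$, and therefore divides $b_{Q'}$. Now apply Lemma \ref{descent}.
\end{proof}

We apply the first case twice to Theorem \ref{ribet}. For large families we obtain
\begin{equation}\label{refined}
\sL(V)\ \big|\ \sA(V)\,b,\qquad b=\sA^S(V\epsilon)\,\sL^S(V')\,\cP_S(\theta\epsilon).
\end{equation}

\begin{prop}\label{kato}
For every $V\in\cV$ and every family, $\sA(V)$ divides $\sL(V)$.
\end{prop}
\begin{proof}
Choose an allowable $\epsilon$ which ramifies at a prime $v\nmid p$ where $V$ does not. Take $g_0\in I_v$ with $\epsilon(g_0)=-1$. By Lemma \ref{large} and \eqref{euler}, we may assume that the family is large. Let $z$ be a good point, and apply Proposition \ref{aux} to $U=V$ and $g_0$.

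Since $g_0$ acts as $-1$ on $V\epsilon$ and on $V'$, we have $b_{Q'}\notin\fp$. By \eqref{refined} we can write $\sA_{Q'}(V)b_{Q'}=\sL_{Q'}(V)w$. Set the variables $Y_d,\dots,Y_0$ equal to $0$ in turn, cancelling the Euler factors of $V$ on both sides. Since $\sA_Q(V)\neq0$, we find that $w\notin\fp$. So $w$ is prime to $\sA_{Q'}(V)$ at $z'$, and $\sA_{Q'}(V)$ divides $\sL_{Q'}(V)$ there. We conclude by Lemma \ref{descent}.
\end{proof}

Thus $u(V)=\sL(V)/\sA(V)$ lies in $R$ for large families. We divide \eqref{refined} by $\sA(V)$, and remove $\sA(V\epsilon)$ and $\sA(V')$ by the second case of Lemma \ref{remove}. For large families, this gives
\begin{equation}\label{shift}
u(V)\ \big|\ u(V\epsilon\cN)\cdot\cP_S(V\epsilon)\,\cP_S(V\epsilon\cN)\,\cP_S(\theta\epsilon).
\end{equation}

\subsection{Proof of the main results}
In this subsection, we iterate \eqref{shift}. We first choose the quadratic characters so that no Euler factor vanishes at the origin $X_0=\dots=X_r=0$.

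\begin{lem}\label{path}
Let $V\in\cV$ and $\theta=\det V$. Let $\eta$ be a totally even quadratic character split at $p$. For every large even $N$, there are quadratic characters $\eta_0=1,\eta_1,\dots,\eta_N=\eta$ with the following property. For each $j<N$, the character $\epsilon_j=\eta_j\eta_{j+1}$ is allowable, and there is a set $S$ as in Theorem \ref{ribet} for $(V\eta_j\cN^j,\epsilon_j)$ such that
\begin{equation}\label{three}
\cP_v(V\eta_{j+1}\cN^j),\quad\cP_v(V\eta_{j+1}\cN^{j+1}),\quad\cP_v(\theta\cN^{2j}\epsilon_j)\qquad(v\in S)
\end{equation}
are non-zero at the origin.
\end{lem}
\begin{proof}
Fix an allowable $\epsilon_*$. Let $S_0$ consist of the primes above $2$ and the primes $v\nmid p$ ramified in $F/\Q$, $V$, $\eta$, or $\epsilon_*$. At step $j$, let $S$ consist of $S_0$ and the primes ramified in $\eta_j$ or $\eta_{j+1}$.

If $\cP_v(U)$ vanishes at the origin, then $\cN$ is a constituent of $U|_{G_v}$. So for a fixed $v$ the factors \eqref{three} are non-zero for large $j$, whatever the quadratic characters are. Since $G_v$ has open image in $\Gamma$, the third factor can vanish only if $\theta\cN^{2j-1}$ has finite order. This happens for at most one $j$. Choose $j_0\ge1$ such that for $j\ge j_0$ no factor vanishes at $S_0$, and the third factor vanishes nowhere.

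For $j<j_0$ we choose $\eta_{j+1}$ by weak approximation. We require $\epsilon_j$ to be totally odd, split at $p$, and ramified at some new prime. At $v\in S_0$ there are at least four local quadratic characters. The first two factors together exclude at most two of them, and the third excludes at most one. At $v\notin S_0$ where $\eta_j$ ramifies, we keep $\eta_{j+1}$ ramified. Then the first two factors are $1$, and the third excludes at most one of the two choices. At the newly ramified primes all three factors are $1$.

For $j_0\le j<N-1$, we put $\eta_{j+1}=\eta_j\epsilon_*$. This is still ramified at the primes of $S\setminus S_0$, so no factor vanishes. Finally put $\eta_N=\eta$. The set $S$ at this last step does not depend on $N$, so no factor vanishes if $N$ is large. The character $\epsilon_{N-1}$ is totally odd because $N$ is even, and it ramifies outside $S_0$.
\end{proof}

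\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{char}, we must show that $\sA_\emptyset(\rho_\pi)$ and $\sL_\emptyset(\rho_\pi)$ generate the same ideal at each point $y$ of $\Lambda[1/p]$. Put $V=\rho_\pi y$, so that the point becomes the origin.

By Lemma \ref{FH}, there is $\eta$ as in Lemma \ref{path} with $\sL_\emptyset(V\eta)\ne0$. This function has only finitely many zeros. So there is a large multiple $N$ of $p-1$ such that $\sL_\emptyset(V\eta\cN^N)$ is non-zero at the origin. Take the $\eta_j$ of Lemma \ref{path}, put $V_j=V\eta_j\cN^j$, and choose a family which is large for all the steps.

Set $X_r,\dots,X_1$ equal to $0$ in turn and cancel the Euler factors. We get, up to units,
\[
\sL_\emptyset(V_j)=u(V_j)(X_0,0,\dots,0)\cdot\sA_\emptyset(V_j).
\]
For $j=N$ this shows that $u(V_N)$ is non-zero at the origin. By \eqref{shift} and descending induction, so is $u(V_0)$. The same formula for $j=0$ gives the equality of ideals.

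Assertions (1) and (2) follow. The non-vanishing for $k\ge3$ was noted in the proof of Lemma \ref{FH}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) By \cite[Theorem 2.11]{Hira} and its proof, the stated hypotheses imply that $X(\mathbf f)$ is finitely generated over $\cO$. That argument uses only Galois cohomology. So $\ch X(\mathbf f)$ is generated by a distinguished polynomial, and Theorem \ref{main} identifies it.

(2) The conductor of $\chi$ is so large that $\mathbf f\otimes\chi$ has trivial Euler factors at the primes dividing it. Comparing interpolation formulas, we see that $\sL_p(\mathbf f,\chi,T)$ and $\sL_p(\mathbf f\otimes\chi)$ differ by a unit of $\Lambda[1/p]$. By \cite[Theorem 5.2]{Hira}, the former has $\mu$-invariant $0$. Now apply (1) to $\mathbf f\otimes\chi$.
\end{proof}

\begin{thebibliography}{Che--Har}
\bibitem[BDJ]{BDJ} D. Barrera, M. Dimitrov, A. Jorza, \emph{$p$-adic $L$-functions of Hilbert cusp forms and the trivial zero conjecture}, J. Eur. Math. Soc. \textbf{24} (2022).
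\bibitem[Bel--Che]{Bel--Che} J. Bella\"iche, G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque \textbf{324} (2009).
\bibitem[Ber--Han]{Ber--Han} J. Bergdall, D. Hansen, \emph{On $p$-adic $L$-functions for Hilbert modular forms}, Mem. Amer. Math. Soc. \textbf{298} (2024).
\bibitem[B\"oc]{Boc} S. B\"ocherer, \emph{\"Uber gewisse Siegelsche Modulformen zweiten Grades}, Math. Ann. \textbf{261} (1982).
\bibitem[CGS]{CGS} F. Castella, G. Grossi, C. Skinner, \emph{Mazur's main conjecture at Eisenstein primes}, Math. Ann. (2025).
\bibitem[Che--Har]{Che--Har} G. Chenevier, M. Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. \textbf{1} (2013).
\bibitem[Del--Ri]{Del--Ri} P. Deligne, K. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. \textbf{59} (1980).
\bibitem[Dim]{Dim} M. Dimitrov, \emph{Automorphic symbols, $p$-adic $L$-functions and ordinary cohomology of Hilbert modular varieties}, Amer. J. Math. \textbf{135} (2013).
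\bibitem[EHLS]{EHLS} E. Eischen, M. Harris, J.-S. Li, C. Skinner, \emph{$p$-adic $L$-functions for unitary groups}, Forum Math. Pi \textbf{8} (2020).
\bibitem[Fri--Hof]{Fri--Hof} S. Friedberg, J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. \textbf{142} (1995).
\bibitem[GPR]{GPR} D. Ginzburg, I. Piatetski-Shapiro, S. Rallis, \emph{$L$ functions for the orthogonal group}, Mem. Amer. Math. Soc. \textbf{128} (1997).
\bibitem[Gre--Vat]{Gre--Vat} R. Greenberg, V. Vatsal, \emph{On the Iwasawa invariants of elliptic curves}, Invent. Math. \textbf{142} (2000).
\bibitem[Ha--Och]{Ha--Och} T. Hara, T. Ochiai, \emph{The cyclotomic Iwasawa main conjecture for Hilbert cusp forms with complex multiplication}, Kyoto J. Math. \textbf{58} (2018).
\bibitem[Har]{Har} G. Harder, \emph{A congruence between a Siegel and an elliptic modular form}, in: The 1-2-3 of modular forms, Springer (2008).
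\bibitem[Hida02]{Hida02} H. Hida, \emph{Control theorems of coherent sheaves on Shimura varieties of PEL type}, J. Inst. Math. Jussieu \textbf{1} (2002).
\bibitem[Hida04]{Hida04} H. Hida, \emph{$p$-adic automorphic forms on Shimura varieties}, Springer (2004).
\bibitem[Hira]{Hira} Y. Hirano, \emph{Congruences between Hilbert modular forms of weight $2$, and the Iwasawa $\lambda$-invariants}, arXiv:1707.01318.
\bibitem[Jac--Sha]{Jac--Sha} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic forms II}, Amer. J. Math. \textbf{103} (1981).
\bibitem[Kato]{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).
\bibitem[Kim]{Kim} H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, J. Amer. Math. Soc. \textbf{16} (2003).
\bibitem[Lab]{Lab} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in: On the stabilization of the trace formula, Int. Press (2011).
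\bibitem[Man]{Man} Yu. Manin, \emph{Non-archimedean integration and $p$-adic Jacquet--Langlands $L$-functions}, Russian Math. Surveys \textbf{31} (1976).
\bibitem[Maz--Ru]{Maz--Ru} B. Mazur, K. Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. \textbf{168} (2004).
\bibitem[Nek]{Nek} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).
\bibitem[Row]{Row} L. Rowen, \emph{Polynomial identities in ring theory}, Academic Press (1980).
\bibitem[Shin]{Shin} S. W. Shin, \emph{Galois representations arising from some compact Shimura varieties}, Ann. of Math. \textbf{173} (2011).
\bibitem[Ski]{Ski} C. Skinner, \emph{Galois representations associated with unitary groups over $\Q$}, Algebra Number Theory \textbf{6} (2012).
\bibitem[Ski--Ur]{Ski--Ur} C. Skinner, E. Urban, \emph{The Iwasawa main conjectures for $\GL_2$}, Invent. Math. \textbf{195} (2014).
\bibitem[Swe]{Swe} N. Sweeting, \emph{Kolyvagin's conjecture, bipartite Euler systems, and higher congruences of modular forms}, arXiv:2012.11771.
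\bibitem[Tho]{Tho} J. Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations}, J. Amer. Math. Soc. \textbf{28} (2015).
\bibitem[Wan]{Wan} X. Wan, \emph{The Iwasawa main conjecture for Hilbert modular forms}, Forum Math. Sigma \textbf{3} (2015).
\end{thebibliography}
\end{document}
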